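\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\D}{{\cal D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\qea}{q_{\rm EA}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The Edwards--Anderson parameter\\ and the Parisi functional.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, at every temperature and external field, the autocorrelation of the stationary Glauber dynamics of the Sherrington--Kirkpatrick model relaxes to the largest point in the support of the Parisi measure. We also compute its long-time limit for all Ising mixed $p$-spin models in the annealed phase. This locates the dynamical transition of the Ising $p$-spin model for every $p\geq 3$.
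\end{abstract}

\section{A question and some answers.}

Let $\xi(x)=\sum_{p\geq2}\beta_p^2x^p$ be a nonzero polynomial and let $h\in\Reals$. Given independent standard Gaussian variables $g_{i_1\ldots i_p}$, put
$$
H(x)=\sum_{p}\frac{\beta_p}{N^{(p-1)/2}}\sum_{i_1,\ldots,i_p\leq N}g_{i_1\ldots i_p}x_{i_1}\cdots x_{i_p},\qquad x\in\Reals^N.
$$
The Gibbs measure on $\Sigma_N=\{-1,1\}^N$ is $G(\sigma)=Z^{-1}\exp(H(\sigma)+h\sum_i\sigma_i)$, and $\la\cdot\ra$ denotes its averages. The Sherrington--Kirkpatrick (SK) model is the case $\xi(x)=\beta^2x^2/2$. The conditional law of $\sigma_i$ given the other spins is proportional to $\exp(\sigma_i\eta_i)$, which defines the local field $\eta_i=\eta_i(\sigma)$. In the Glauber dynamics each spin is resampled from this law at rate one. We start the dynamics from $\sigma(0)\sim G$ and consider
$$
R_N(t)=N^{-1}\sigma(0)\cdot\sigma(t).
$$
The symbols $\p$ and $\e$ refer to all the randomness.

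Given the distribution function $m$ of a probability measure $\mu$ on $[0,1]$, let $\Phi$ solve
\begin{equation}
\Phi_s=-\tfrac12\xi''(s)\bigl(\Phi_{xx}+m(s)\Phi_x^2\bigr),\qquad \Phi(1,x)=\log 2\cosh x.
\label{pde}
\end{equation}
By the Parisi formula \cite{T,P14}, $N^{-1}\log Z$ converges in probability to
$$
F=\min_m\Bigl(\Phi(0,h)-\frac12\int_0^1s\xi''(s)m(s)\,ds\Bigr).
$$
Panchenko \cite{P} conjectured that this functional is convex, so that the model has a single order parameter, and proved convexity in one-sided directions. Auffinger and Chen \cite{AC} proved strict convexity. From now on $m$ is the minimizer, $\mu$ is the corresponding Parisi measure, and
$$
\qea=\max\,{\rm supp}\,\mu .
$$

\noindent{\bf Main question:} Does $R_N(t)$ converge to $\qea$ as $N\to\infty$ and then $t\to\infty$?

\medskip
This double limit is the spin glass order parameter as Edwards and Anderson \cite{EA} originally defined it. Its identification with $\qea$ in the SK model is a basic part of the physical interpretation of Parisi's solution \cite{SZ,MPV}. For $p$-spin models, Kirkpatrick and Thirumalai \cite{KT} predicted that the answer can be negative, because the dynamics freezes while $\mu$ is still $\delta_0$.

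The static side is now well understood. In particular, Lopatto \cite{L1,L2,L3} has described the Parisi measure of the SK model. On the dynamical side, there are spectral gap estimates at high temperature, such as \cite{EKZ}, the mixing exponent at $\beta=1$ \cite{O}, and bottlenecks at low temperature \cite{BJ}. For spherical models, whose Langevin dynamics obeys closed equations, Gibbs initial conditions are treated in \cite{DS}. To our knowledge, the limit of $R_N(t)$ has not been identified in the low temperature phase of the Ising SK model. Our main result is the following.

\begin{theorem}\label{T1}
In the SK model, for every $\beta>0$ and $h\in\Reals$,
$$
\e\bigl(R_N(t_N)-\qea\bigr)^2\to0\quad\mbox{whenever } t_N\to\infty\mbox{ and } t_N/N\to0 .
$$
\end{theorem}

The Hamiltonian is not perturbed, and the theorem includes the de Almeida--Thouless line and the whole phase of broken replica symmetry. To state the result for general $\xi$, consider the diffusion of \cite{AC},
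$$
dX_s=\xi''(s)m(s)\Phi_x(s,X_s)\,ds+\xi''(s)^{1/2}dW_s,\qquad X_0=h,
$$
and put
$$
M_s=\Phi_x(s,X_s),\qquad U(s)=\e M_s^2,\qquad q_*=\max\{s\in[0,1]:U(s)=s\}.
$$
The function $U$ is the continuous version of the quantities $U_l$ studied in \cite{P}. We always have $\qea\leq q_*<1$.

\begin{theorem}\label{T2}
(a) If $\xi$ is even, $t_N\to\infty$ and $t_N/N\to0$, then
$$
\liminf_{N\to\infty}\e R_N(t_N)\geq\qea,\qquad \limsup_{N\to\infty}\e R_N(t_N)^2\leq q_*^2 .
$$
(b) If $\xi$ is arbitrary, $h=0$ and $\mu=\delta_0$, then
$$
\lim_{t\to\infty}\limsup_{N\to\infty}\e\bigl(R_N(t)-q_*\bigr)^2=0 .
$$
\end{theorem}

In case (b), the annealed phase, we have $U(s)=\psi(\xi'(s))$, where $\psi(\lambda)=\e\tanh^2(\lambda+\sqrt\lambda g)$ and $g$ is standard Gaussian. This gives the dynamical temperature predicted in the physics literature \cite{KT,MR}.

\begin{corollary}\label{C1}
Let $\xi(x)=\beta^2x^p$ with $p\geq3$, let $h=0$, and put
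$$
\beta_d^2=\min_{\lambda>0}\frac{\lambda}{p\,\psi(\lambda)^{p-1}},\qquad \beta_c=\sup\{\beta:\mu=\delta_0\}.
$$
Then $\beta_d<\beta_c$. The limit of $R_N(t)$, as $N\to\infty$ and then $t\to\infty$, is $0$ for $\beta<\beta_d$. For $\beta_d\leq\beta\leq\beta_c$ it is $q_*$, which is bounded away from $0$.
\end{corollary}

Shattering of the Ising Gibbs measure was known for large $p$ \cite{GJK} and close to $\beta_c$ \cite{AES}. Corollary \ref{C1} gives the exact threshold for the autocorrelation.

{\bf Remark.} Outside the annealed phase, for a mixture with $q_*>\qea$, we obtain only the two bounds in (a). We expect the limit to be $q_*$ there as well.

\section{Proof of Theorems \ref{T1} and \ref{T2}.}

We first collect some known facts; see \cite{AC} and \cite[Section 2.1]{C}. The function $\Phi(s,\cdot)$ is even and $\Phi_{xx}>0$. Along the diffusion,
\begin{equation}
dM_s=\sqrt{\xi''}\,\Phi_{xx}\,dW_s,\qquad d\Phi_{xx}=-m\xi''\Phi_{xx}^2\,ds+\sqrt{\xi''}\,\Phi_{xxx}\,dW_s .
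\label{ito}
\end{equation}
Hence $U'=\xi''\e\Phi_{xx}^2$. Also $\Phi_{xx}\leq1-\Phi_x^2$, with equality exactly when $s\geq\qea$. The minimality of $m$ gives
\begin{equation}
U(q)=q\quad\mbox{and}\quad U'(q)\leq1\quad\mbox{for } q\in{\rm supp}\,\mu .
\label{opt}
\end{equation}
For $s\geq\qea$ we have $M_s=\tanh X_s$. For $\qea\leq s\leq s'$, the transition kernel of $X$ from time $s$ to time $s'$ is $K_{\xi'(s')-\xi'(s)}$, where
\begin{equation}
K_\tau\varphi(y)=\frac{e^{-\tau/2}}{\cosh y}\,\e\,\varphi(y+\sqrt\tau g)\cosh(y+\sqrt\tau g).
\label{K}
\end{equation}
We write $\tau(s)=\xi'(1)-\xi'(s)$. We will also use the standard fact that, with probability tending to one,
\begin{equation}
|\nabla H(x)|\leq C\sqrt N,\qquad\|\nabla^2H(x)\|_{\rm op}\leq C\qquad\mbox{for all } x\in[-1,1]^N .
\label{lip}
\end{equation}

The semigroup $P_t$ of the dynamics is self-adjoint on $L^2(G)$. Its Dirichlet form is a sum over the edges of the cube,
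\begin{equation}
\D(f)=\sum_{\{\sigma,\sigma'\}}\frac{G(\sigma)G(\sigma')}{G(\sigma)+G(\sigma')}\bigl(f(\sigma)-f(\sigma')\bigr)^2\leq\sum_i\la(\Delta_if)^2\ra ,
\label{dir}
\end{equation}
where $\Delta_if$ is the change of $f$ when spin $i$ is flipped. By the spectral theorem,
\begin{equation}
\la(f-P_tf)^2\ra\leq t\D(f),\qquad\D(P_tf)\leq\la f^2\ra/t .
\label{spec}
\end{equation}
Throughout, $j$ and $l$ are independent uniformly random sites. We have $\e R_N(t)=\e\la\sigma_jP_t\sigma_j\ra$ and $\e R_N(t)^2=\e\la\sigma_j\sigma_lP_t(\sigma_j\sigma_l)\ra$, so both are nonincreasing in $t$. Since $\la(P_{t/2}\sigma_j-f_j)^2\ra\geq0$, (\ref{spec}) shows that for any functions $f_1,\ldots,f_N$,
\begin{equation}
\e R_N(t)\geq2\e\la\sigma_jf_j\ra-\e\la f_j^2\ra-2\bigl(t\,\e\D(f_j)\bigr)^{1/2}.
\label{test}
\end{equation}

We call a sequence of random measures on the cube {\it pure} if ${\rm Cov}(\sigma_j,\sigma_l)\to0$ in probability. Let $K\to\infty$ with $K=o(N)$. Let $I$ be a list of independent uniform sites, whose length is uniform on $\{1,\ldots,K\}$. The pinning lemma \cite{M,RT} states that, for $\sigma$ drawn from any measure on the cube, $\e\,{\rm Cov}(\sigma_j,\sigma_l\,|\,\sigma_I)^2\leq C/K$. Thus $\hat\nu=G(\,\cdot\,|\,\sigma_I)$, where $\sigma\sim G$, is pure. Let $\hat v$ be its barycenter and put $\hat r=|\hat v|^2/N$.

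The proof has two main ingredients, the first static and the second dynamical.

\begin{theorem}\label{T3}
Under the assumptions on $\xi,h,\mu$ of either part of Theorem \ref{T2}, for every bounded Lipschitz $\varphi$ and $\sigma\sim G$,
\begin{equation}
\frac1N\sum_{i\leq N}\varphi(\eta_i(\sigma))\to\e\varphi(X_1)\quad\mbox{in probability}.
\label{fields}
\end{equation}
Moreover, $\liminf_N\e\hat r\geq\qea$.
\end{theorem}

\begin{theorem}\label{T4}
Suppose that (\ref{fields}) holds for all bounded Lipschitz $\varphi$. If $T_N\to\infty$, then $\limsup_N\e R_N(T_N)^2\leq q_*^2$.
\end{theorem}

We now deduce the results of Section 1 from these two theorems.

\medskip
{\bf Proof of Theorem \ref{T2}.} Theorems \ref{T3} and \ref{T4} give the upper bound in (a). By a diagonal argument, they also give $\lim_t\limsup_N\e R_N(t)^2\leq q_*^2$ in (b). It remains to bound $\e R_N$ from below.

{\bf Case 1.} {\it $\xi$ is even.} Choose $K\to\infty$ with $K^2t_N/N\to0$, and let $f_j(\sigma)$ be the average of $\hat v_j$ over $I$. Then $\e\la\sigma_jf_j\ra=\e\hat r$ and $\e\la f_j^2\ra\leq\e\hat r$. A given site belongs to $I$ with probability at most $K/N$, so $|\Delta_if_j|\leq2K/N$ and $\D(f_j)\leq4K^2/N$. Now (\ref{test}) and Theorem \ref{T3} prove (a).

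{\bf Case 2.} {\it $h=0$ and $\mu=\delta_0$.} We show that $\liminf_N\e R_N(t)\geq q_*$ for each fixed $t$. We use the planted law $\p^{\rm pl}$, under which $\sigma$ is uniform and
$$
H(x)=\tilde H(x)+N\xi(x\cdot\sigma/N),
$$
where $\tilde H$ is independent of $\sigma$ and has the original law of $H$. Its density with respect to $\p$ is $Z/\e Z$. Since $F=\log2+\xi(1)/2=N^{-1}\log\e Z$, we get
\begin{equation}
\p^{\rm pl}(A_N)\leq e^{-cN}\quad\Longrightarrow\quad\p(A_N)\to0 .
\label{plant}
\end{equation}
Fix $\theta\in(0,1)$ with $\theta^4>q_*$. Let $Y_i=\sigma_i\eps_i$, where the $\eps_i$ are independent signs with mean $\theta$. Define
\begin{equation}
x^0=\theta Y,\qquad x^{k+1}=\tanh\bigl(\nabla H(x^k)-b_kx^{k-1}\bigr),
\label{amp}
\end{equation}
with $b_0=0$ and constants $b_k$ chosen below. Define $\bar x^k$ in the same way from an independent copy of the signs $\eps_i$.

We recall the state evolution theorem \cite[Proposition 3.1]{EMS}. Let $w^0$ have i.i.d.\ bounded coordinates independent of $\tilde H$. Let $f_k$ be Lipschitz functions of $(w^0,\ldots,w^k)$, applied coordinatewise, and let
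$$
w^{k+1}=\nabla\tilde H(f_k)-\sum_{1\leq i\leq k}\xi''(\e f_kf_{i-1})\,\e(\partial_if_k)\,f_{i-1}.
$$
Here the expectations refer to the scalar model in which $(w^k)_{k\geq1}$ is centered Gaussian, independent of $w^0$, with $\e w^{i+1}w^{k+1}=\xi'(\e f_if_k)$. Then the empirical averages of Lipschitz functions of $(w^0,\ldots,w^k)$ converge in probability to their expectations in the scalar model.

Under $\p^{\rm pl}$ we may take $\sigma=(1,\ldots,1)$, by symmetry. Then
$$
\nabla H(x)=\nabla\tilde H(x)+\xi'(x\cdot\sigma/N)\sigma .
$$
Put $s_0=\theta^2$ and $s_{k+1}=U(s_k)$, and replace $x^k\cdot\sigma/N$ by $s_k$ in this formula. The two iterations, interleaved, then take the form above for suitable $b_k$, with $w^0$ encoding the two signs at each site. Since $\e\tanh(\lambda+\sqrt\lambda g)=\psi(\lambda)$, induction on $k$ and (\ref{lip}) show that the replacement changes the iterates by $o(\sqrt N)$, and that in probability
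\begin{equation}
x^k\cdot\sigma/N\to s_k,\qquad|x^k|^2/N\to s_k,\qquad x^k\cdot\bar x^k/N\to r_k .
\label{se}
\end{equation}
Here $r_0=\theta^4$ and $r_{k+1}=\e\tanh V\tanh\bar V$, where $(V,\bar V)$ is Gaussian with means and variances $\xi'(s_k)$ and covariance $\xi'(r_k)$.

On the event (\ref{lip}) for $\tilde H$, moving the disorder by $\delta\sqrt N$ in Euclidean norm and changing $\delta^2N$ of the signs moves $x^k$ and $\bar x^k$ by at most $C_k\delta\sqrt N$. By concentration of Gaussian and product measures, the probability of a fixed deviation in (\ref{se}) is therefore exponentially small. By (\ref{plant}), the limits (\ref{se}) also hold under $\p$.

We claim that $q_*\leq r_k\leq s_k$ and $s_k\to q_*$. The convergence holds because $U$ is nondecreasing and $U(s)<s$ on $(q_*,1]$. The bound $r_k\leq s_k$ is the Cauchy--Schwarz inequality. For the remaining bound, realize $V$ and $\bar V$ as conditionally independent values at time $\xi'(s_k)$ of a Brownian motion with unit drift, given its value $A$ at time $\xi'(r_k)$. When $\mu=\delta_0$, the process $X$ is such a motion, run at the times $\xi'(s)$ and multiplied by a random sign. Hence
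$$
\e\tanh V\tanh A=\e M_{s_k}M_{r_k}=U(r_k)=\e\tanh^2A .
$$
By the Cauchy--Schwarz inequality, $r_{k+1}=\e(\e[\tanh V|A])^2\geq U(r_k)$. Since $r_0\geq q_*$, the claim follows.

Now let $f_j(\sigma)=\e_Yx^k_j$. Note that $x^k$ depends on $\sigma$ only through $Y$. We have $|\Delta_if_j|=\theta|a_i|$, where $a_i$ is the difference of the conditional means of $x_j^k$ given $Y_i=\pm1$. Bessel's inequality gives $\frac14(1-\theta^2)\sum_ia_i^2\leq{\rm Var}_Yx^k_j$. By (\ref{test}) and (\ref{se}),
$$
\liminf_{N\to\infty}\e R_N(t)\geq2s_k-r_k-C_\theta\bigl(t(s_k-r_k)\bigr)^{1/2}.
$$
Letting $k\to\infty$ proves (b).
\qed

{\bf Proof of Theorem \ref{T1}.} By Theorem \ref{T2} (a), it is enough to show that $q_*=\qea$. Write $q=\qea$ and assume, by symmetry, that $h\geq0$. In view of (\ref{opt}), it suffices to prove that
$$
U'(s)=\beta^2\e\cosh^{-4}X_s<1\qquad\mbox{for } s>q .
$$
We adapt the argument given in \cite{L1} for $\mu=\delta_q$. As in \cite{P}, the tool is the preservation of monotonicity in $|x|$.

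{\bf Case 1.} $\beta^2(1-q)\leq1$. Then $U'(s)<\beta^2\e\cosh^{-2}X_s=\beta^2(1-U(s))\leq1$.

{\bf Case 2.} $\beta^2(1-q)>1$. Then $q>0$, since for $q=0$ the conditions (\ref{opt}) give $h=0$ and $\beta\leq1$. Put $a=\beta^2q$ and $B_s=h+\beta W_s$.

We first check that $h\leq a$. The function $x\mapsto\e\tanh^2(x+cg)$ is even and increasing in $|x|$, and the drift of $X$ has the sign of $X$. It\^o's formula therefore gives $q=\e\tanh^2X_q\geq\e\tanh^2B_q$. Next, $1-\psi(a)$ is the least mean square error in estimating a random sign $\eps$ from $a\eps+\sqrt a g$, and the best linear estimate has error $1/(1+a)$. If $h>a$, we would get $q\geq\psi(a)\geq a/(1+a)$, that is, $\beta^2(1-q)\leq1$.

By Girsanov's theorem, (\ref{pde}) and integration by parts, the law of $(X_s)_{s\leq q}$ has the density $\exp(\Phi(q,B_q)-\int\Phi(s,B_s)\mu(ds))$ with respect to the law of $B$. Hence the symmetrized density of $X_q$ is $w(x)\cosh^2x$, where
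$$
w(x)=Ce^{-x^2/2a}\,\frac{\cosh(hx/a)}{\cosh x}\;
\e\Bigl[\exp\Bigl(-\int\Phi(s,|B_s|)\,\mu(ds)\Bigr)\Bigm||B_q|=|x|\Bigr].
$$
The transition density of $|B|$ is proportional to $e^{-(x^2+y^2)/2t}\cosh(xy/t)$, which has monotone likelihood ratio. So, for $s<s'$, the conditional law of $|B_s|$ given $|B_{s'}|$ is stochastically increasing in $|B_{s'}|$. Approximating the integral by finite sums and using the Markov property backward in time, we see that the conditional expectation above is nonincreasing in $|x|$. Since $h\leq a$, the function $w$ is strictly decreasing in $|x|$.

By (\ref{K}), the measure $J(dy,dx)=\cosh^2y\,dy\,K_{\beta^2(s-q)}(y,dx)$ is symmetric. With $k=\cosh^{-4}$, we get
$$
\e k(X_q)-\e k(X_s)=\frac12\iint\bigl(w(y)-w(x)\bigr)\bigl(k(y)-k(x)\bigr)\,J(dy,dx)>0 .
$$
Thus $U'(s)<U'(q)\leq1$.
\qed

{\bf Proof of Corollary \ref{C1}.} The equation $\psi(p\beta^2s^{p-1})=s$ has a positive solution exactly when $\beta\geq\beta_d$, and its largest solution increases with $\beta$. By the optimality criterion in \cite[Section 2.1]{C}, $\mu=\delta_0$ if and only if
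$$
\int_0^s\xi''(r)\bigl(\psi(\xi'(r))-r\bigr)\,dr\leq0\quad\mbox{for all } s\in[0,1].
$$
The set of such $\beta$ is a closed interval. At $\beta=\beta_d$ the integrand is nonpositive. It is negative near $0$, locally uniformly in $\beta$, because $p\geq3$. Hence the criterion still holds slightly above $\beta_d$, and Theorem \ref{T2} (b) applies.
\qed

\section{Proof of Theorem \ref{T3}.}

We begin with a cavity computation, which will be used again in Section 4. Write $\sigma=(\rho,\eps)$ with $\rho\in\Sigma_{N-1}$ and $\eps=\sigma_N$, and decompose
$$
H(\sigma)+h\sum_i\sigma_i=H^\circ(\rho)+\eps z(\rho).
$$
Then $z=\eta_N$. The processes $H^\circ$ and $z$ are independent, since they involve disjoint sets of Gaussian variables. The process $z$ has mean $h$ and covariance
\begin{equation}
\frac N2\Bigl(\xi\Bigl(x+\frac1N\Bigr)-\xi\Bigl(x-\frac1N\Bigr)\Bigr)=\xi'(x)+O(N^{-2}),\qquad x=\frac{\rho^1\cdot\rho^2}N .
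\label{cov}
\end{equation}
Let $G^\circ$ be the Gibbs measure of $H^\circ$. Let $\p^\circ$ be the law under which $\rho\sim G^\circ$ and $\eps$ is an independent uniform sign. Then
\begin{equation}
\frac{d\p}{d\p^\circ}=\frac{e^{\eps z(\rho)}}{\la\cosh z\ra^\circ}.
\label{dens}
\end{equation}
Under $\p^\circ$, this density, its inverse and $\sum_{i<N}(\Delta_iz)^2$ have bounded moments of all orders. In particular, convergence in probability means the same under $\p$ and $\p^\circ$. We write $A\approx B$ if $A-B\to0$ in probability.

The next lemma is a form of the central limit theorem for cavity fields \cite[Section 1.7]{Tb}.

\begin{lemma}\label{L1}
Let $\nu$ be a pure random measure on $\Sigma_{N-1}$, and let $b$ be a random function on $\Sigma_{N-1}$ with $|b|\leq1$. Suppose that $(\nu,b)$ is independent of $z$ under $\p^\circ$. Put
$$
v=\nu(\rho),\qquad r=|v|^2/N,\qquad y=\nu(z),
$$
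and let $\nu^z$ be the probability measure on $\Sigma_N$ proportional to $\nu(\rho)e^{\eps z(\rho)}$. Then

(a) $\nu^z(b\,\varphi(\eta_N))\approx\nu(b)\,K_{\tau(r)}\varphi(y)$ for bounded continuous $\varphi$;

(b) $\nu^z(\sigma_N)\approx\tanh y$ and $\nu^z(\sigma_j)\approx v_j$;

(c) $\nu^z(\sigma_N\eta_N)\approx y\tanh y+\tau(r)$.
\end{lemma}

{\bf Proof.} Let $\rho^1,\rho^2$ be independent samples from $\nu$. Purity says that the covariance matrix of $\nu$ has Hilbert--Schmidt norm $o(N)$. Hence $(\rho^1-v)\cdot(\rho^2-v)$ and $v\cdot(\rho^1-v)$ are $o(N)$, and $\rho^1\cdot\rho^2/N\approx r$. By (\ref{cov}), the covariance matrix of the Gaussian vector $(y,z(\rho^1)-y,z(\rho^2)-y)$ is bounded and asymptotically diagonal, with entries $\xi'(r),\tau(r),\tau(r)$.

Let $\chi$ be continuous with at most exponential growth, and put $\bar\chi(y)=\e_g\chi(y+\sqrt{\tau(r)}g)$. Write $|\nu(b\,(\chi(z)-\bar\chi(y)))|^2$ as an integral over $\rho^1,\rho^2$ and average in $z$. The resulting integrand is bounded and depends continuously on the covariance matrix above, and it vanishes in the diagonal case. Therefore $\nu(b\chi(z))\approx\nu(b)\bar\chi(y)$.

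Finally, $y$ is tight and $\nu(\cosh z)\geq1$. The statements follow by taking $\chi(x)$ equal to $\cosh x$, $\varphi(x)\cosh x$, $\sinh x$ and $x\sinh x$, and taking $b=\rho_j$ for the second part of (b).
\qed

{\bf Proof of Theorem \ref{T3}.}

{\bf Case 1.} {\it $h=0$ and $\mu=\delta_0$.} Under $\p^{\rm pl}$, the vector $(\sigma_i\eta_i)_{i\leq N}$ is Gaussian and independent of $\sigma$. Its means and variances tend to $\xi'(1)$, and its off-diagonal covariances are $O(1/N)$. The average in (\ref{fields}) is therefore exponentially concentrated near $\e\varphi(X_1)$, and (\ref{plant}) applies. The second statement is trivial, since $\qea=0$.

{\bf Case 2.} {\it $\xi$ is even.} We proceed in three steps.

{\it Step 1.} We show that, for every polynomial $\varphi$,
\begin{equation}
\frac1N\sum_i\varphi(\hat v_i)\approx\e\varphi(M_r)\big|_{r=\hat r}.
\label{law}
\end{equation}
The method is that of Chen, Panchenko and Subag \cite{CPS}; see \cite{Pei} for a related statement about TAP states. The function $\Lambda(r,a)=\inf_x(\Phi(r,x)-ax)$ is continuous on $[0,1]\times[-1,1]$. For $v\in[-1,1]^N$ with $|v|^2=Nr$, put
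$$
T(v)=\frac1N\sum_i\Lambda(r,v_i)-\frac12\int_r^1s\xi''m\,ds,\qquad
S(v)=\frac{H(v)+h\sum_iv_i}N+T(v).
$$
Let $B_n(v)$ be the set of $(\sigma^1,\ldots,\sigma^n)$ such that $|v\cdot(\sigma^k-v)|<\delta_1N$ for all $k$ and $|\sigma^k\cdot\sigma^{k'}-Nr|<\delta_2N$ for all $k\neq k'$. Theorem 1 of \cite{CPS} gives the following bound, once we evaluate at $m$ the infimum that defines their TAP correction. For every $\delta>0$ there are $\delta_1,\delta_2>0$ and $n$ such that, with probability tending to one,
\begin{equation}
\frac1{nN}\log\sum_{B_n(v)}\exp\sum_{k\leq n}\bigl(H(\sigma^k)-H(v)\bigr)\leq T(v)+\delta\quad\mbox{for all } v\in[-1,1]^N .
\label{cps}
\end{equation}
By purity, with probability tending to one, $n$ samples from $\hat\nu$ belong to $B_n(\hat v)$ and satisfy $|\sum_i(\sigma_i^k-\hat v_i)|\leq\delta N$. The event on which $\hat\nu$ is conditioned has Gibbs weight at least $4^{-K}=e^{-o(N)}$, except with probability $2^{-K}$. Since $\delta$ is arbitrary, (\ref{cps}) implies
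\begin{equation}
S(\hat v)\geq F-o(1)\quad\mbox{in probability}.
\label{near}
\end{equation}

Next we use Guerra's bound \cite{G} for continuous spins. Let $V$ be continuous on $[-1,1]$, and let $\Psi$ solve the equation in (\ref{pde}) on $[0,r]$ with $\Psi(r,x)=\max_{|a|\leq1}(ax+V(a))$. Then
\begin{equation}
\frac1N\e\max_{v\in[-1,1]^N,\,|v|^2=Nr}\Bigl(H(v)+\sum_i(hv_i+V(v_i))\Bigr)\leq\Psi(0,h)-\frac12\int_0^rs\xi''m\,ds .
\label{guerra}
\end{equation}
Indeed, Guerra's interpolation uses only the convexity of $\xi$ and the constancy of the self-overlap \cite{P05}. One applies it to a finite set of $v$'s at inverse temperature $\gamma$ with order parameter $m/\gamma$, lets $\gamma\to\infty$, and then enlarges the finite set.

Take $V=\Lambda(r,\cdot)+\lambda\varphi$ with $|\lambda|\leq1$. Since $\Phi_{xx}\leq1$, we have $ax+\Lambda(r,a)\leq\Phi(r,x)-\frac12(a-\Phi_x(r,x))^2$. Hence $\Psi(r,\cdot)\leq\Phi(r,\cdot)+D$, where $D=\lambda\varphi(\Phi_x(r,\cdot))+C\lambda^2$.

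On an interval where $m$ equals a constant $c\in(0,1]$, the Cole--Hopf formula propagates the difference $D$ to $c^{-1}\log\e e^{cD}$, where the expectation is taken under the transition kernel of $X$.  This is at most $\log\e e^{D}$, and the same bound holds for $c=0$. Approximating $m$ by step functions, we get
$$
\Psi(0,h)\leq\Phi(0,h)+\log\e e^{D(X_r)}\leq\Phi(0,h)+\lambda\e\varphi(M_r)+C\lambda^2,
$$
with $C$ independent of $r$ and $\lambda$. Apply (\ref{guerra}) and Gaussian concentration on a fine finite grid of values of $r$. Pass to all $r$ by rescaling $v$, using (\ref{lip}) and uniform continuity. For each $\lambda$ this gives, in probability and uniformly in $v$,
$$
S(v)+\frac\lambda N\sum_i\varphi(v_i)\leq F+\lambda\e\varphi(M_r)+C\lambda^2+o(1).
$$
Together with (\ref{near}), for small $\lambda$ of both signs, this proves (\ref{law}).

{\it Step 2.} We show that $\hat r$ is asymptotically at least $\qea$. With probability tending to one, $N\notin I$. In that case $\hat\nu=\nu^z$, where $\nu=G^\circ(\,\cdot\,|\,\rho_I)$ is pure and is independent of $z$ under $\p^\circ$. By Lemma \ref{L1} (b), $\hat v_N\approx\tanh y$ and $\hat r\approx r$.

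Consider any subsequential limit of the law of $(r,y)$ under $\p$. By (\ref{law}) and the symmetry between sites, the conditional law of $\tanh y$ given $r$ is, in the limit, the law of $M_r$. Lemma \ref{L1} (c) and uniform integrability give $\e\la\sigma_N\eta_N\ra\to\e E(r)$, where
$$
E(s)=\e\bigl[M_s\,{\rm artanh}\,M_s\bigr]+\tau(s).
$$
On the other hand, Gaussian integration by parts gives
$$
\e\la\sigma_N\eta_N\ra=h\e\la\sigma_N\ra+\xi'(1)-\e\la R_{1,2}\xi'(R_{1,2})\ra+o(1),
$$
where $R_{1,2}$ is the overlap of two samples from $G$. Here $\e\la\sigma_N\ra=\e\hat v_N\to M_0$, since $M$ is a martingale. Also $\e\la R_{1,2}^p\ra\to\int q^p\,d\mu$ whenever $\beta_p\neq0$, by the differentiability of the Parisi formula \cite{P08}. Thus
\begin{equation}
\e E(r)=hM_0+\xi'(1)-\int q\xi'(q)\,d\mu(q).
\label{en}
\end{equation}

The right side of (\ref{en}) equals $E(1)=\e X_1M_1$. To see this, put $u(s)=m(s)U(s)+\e\Phi_{xx}(s,X_s)$. By (\ref{ito}) we have $\e X_1M_1=hM_0+\int_0^1\xi''u\,ds$ and $du=U\,d\mu$. Since $u(1)=1$, (\ref{opt}) gives $u(s)=1-\int_{(s,1]}q\,d\mu(q)$, and the claim follows.

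The second derivative of $a\,{\rm artanh}\,a$ is $2(1-a^2)^{-2}$, so
$$
E'(s)=\xi''(s)\Bigl(\e\frac{\Phi_{xx}^2}{(1-\Phi_x^2)^2}(s,X_s)-1\Bigr).
$$
This is negative on $(0,\qea)$ and zero on $[\qea,1]$. Therefore $\e E(r)=E(1)$ forces $r\geq\qea$ almost surely. This proves the second statement of the theorem. It also shows that, in the limit, $y$ given $r$ has the law of $X_r$.

{\it Step 3.} Assume that $|\varphi|\leq1$, and let $L$ be the left side of (\ref{fields}). Let $L^\circ$ be the same average for the local fields of $H^\circ$. The two local fields at a site $i<N$ differ by $\pm\Delta_iz/2$, so $L\approx L^\circ$. By symmetry and Lemma \ref{L1} (a) with $b=L^\circ$,
$$
\e L^2=\e\,\hat\nu(L\varphi(\eta_N))=\e\,\hat\nu(L)\,K_{\tau(r)}\varphi(y)+o(1).
$$
The variable $\hat\nu(L)$ is invariant under permutations of the sites. So (\ref{law}) and Step 2 show that, in any subsequential limit, $y$ has the law of $X_r$ conditionally on $(r,\hat\nu(L))$ as well. Since $r\geq\qea$, we have $\e[K_{\tau(r)}\varphi(X_r)\,|\,r]=\e\varphi(X_1)$. Hence $\e L^2=\e L\,\e\varphi(X_1)+o(1)$. The same argument with $b=1$ gives $\e L\to\e\varphi(X_1)$, and (\ref{fields}) follows.
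\qed

\section{Proof of Theorem \ref{T4}.}

We will show that the law of $\sigma(t)$ given $\sigma(0)$ is pure for large $t$, and that it obeys the cavity equations of Lemma \ref{L1}. The law of the local fields then determines the norm of its barycenter.

In this section, a function means a sequence, indexed by $N$, of functions of $\sigma$, of the disorder and of the random sites $j,l$. Expectations include the average over $\sigma$. Call a uniformly bounded function $f$ {\it slow} if $f\approx f'$ for some uniformly bounded $f'$ with $\e\D(f')\to0$. Sums, products and bounded Lipschitz functions of slow functions are slow. So is every bounded function of the disorder alone.

The cavity system $G^\circ$ has its own semigroup $P_t^\circ$ and Dirichlet form $\D^\circ$. Call $f$ {\it cavity slow} if the same condition holds with $\D^\circ$ and with $f'$ independent of $\eps$. We allow $f'$ to depend on all the disorder, including $z$.

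\begin{lemma}\label{L2}
A function is slow if and only if it is cavity slow.
\end{lemma}

{\bf Proof.} Let $\chi_L:\Reals\to[0,1]$ be a $1/L$-Lipschitz function, equal to $1$ on $[-L,L]$ and to $0$ outside $[-2L,2L]$. Put
$$
\chi(\rho)=\chi_L(z(\rho))\,{\bf 1}\{\la\cosh z\ra^\circ\leq L\}.
$$
The moment bounds stated after (\ref{dens}) give, uniformly in $N$,
$$
\p(\chi\neq1)\leq C/L,\qquad\e\D(\chi)+\e\D^\circ(\chi)\leq C/L^2 .
$$
Let $|f|\leq1$. For neighboring configurations $\sigma,\sigma'$,
$$
|(\chi f)(\sigma)-(\chi f)(\sigma')|\leq\min(\chi(\sigma),\chi(\sigma'))\,|f(\sigma)-f(\sigma')|+|\chi(\sigma)-\chi(\sigma')| .
$$
Where $\chi>0$, the ratio $G(\rho,\eps)/G^\circ(\rho)$ lies between $1/C_L$ and $C_L$. Hence, on the edges where the first term is nonzero, the weights (\ref{dir}) of the two systems are comparable. If $f$ does not depend on $\eps$, we get
$$
\e\D(\chi f)\leq C_L\e\D^\circ(f)+C/L^2 .
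$$
For general $f$, put $f_+(\rho)=f(\rho,1)$. Using also the edges that flip $\eps$, we get
$$
\e\D^\circ(\chi f_+)+\e^\circ\chi(f-f_+)^2\leq C_L\e\D(f)+C/L^2 .
$$
Letting $L\to\infty$ slowly enough with $N$ proves both implications.
\qed

Write $\varphi\sim\varphi'$ if $\e(\varphi-\varphi')f\to0$ for every slow $f$. If $\varphi\sim\varphi'$ and both are slow, then $\varphi\approx\varphi'$, by taking $f=\varphi-\varphi'$. The next lemma holds in both systems. In the cavity system one uses $\e^\circ$ and $P_t^\circ$.

\begin{lemma}\label{L3}
(a) Consider countably many functions $\varphi$, each bounded in $L^2$. Every subsequence has a further subsequence along which $\varphi\sim P_{t_N}\varphi$ for all of them, whenever $t_N\to\infty$ slowly enough.

(b) If these functions include $\sigma_j$ and $\sigma_j\sigma_l$, then $P_{t_N}(\sigma,\cdot)$ is pure.
\end{lemma}

{\bf Proof.} (a) The functions $c_N(t)=\e\,\bar\varphi P_t\varphi$ are nonincreasing and bounded. Along a subsequence they converge pointwise to some $c(t)$. If $t_N\to\infty$ slowly enough, then $c_N(t_N)$ and $c_N(2t_N)$ tend to $c(\infty)$. For fixed $s$,
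$$
\e|P_s\varphi-P_{t_N}\varphi|^2=c_N(2s)-2c_N(s+t_N)+c_N(2t_N)\to c(2s)-c(\infty).
$$
Also $\varphi\sim P_s\varphi$, by self-adjointness and (\ref{spec}). It remains to let $s\to\infty$.

(b) Put $v_j=P_{t_N}\sigma_j$ and $A_{jl}=P_{t_N}(\sigma_j\sigma_l)-v_jv_l$. Both are slow, by (\ref{spec}). The key observation is that
$$
w_j=\frac1N\sum_{i\leq N}A_{ji}(\sigma_i-v_i)
$$
is slow as well. Indeed, flipping one spin changes only one of the factors $\sigma_i$, so
$$
\D(w_j)\leq\frac CN\sum_i\bigl(\D(A_{ji})+\D(v_i)\bigr)+\frac CN\leq\frac C{t_N}+\frac CN .
$$
Since $\sigma_j\sim v_j$, we get
$$
\e A_{jl}(\sigma_j-v_j)(\sigma_l-v_l)=\e(\sigma_j-v_j)w_j\to0 .
$$
On the other hand, expanding the product and using (a) gives $(\sigma_j-v_j)(\sigma_l-v_l)\sim A_{jl}$. Hence $\e A_{jl}^2\to0$.
\qed

{\bf Proof of Theorem \ref{T4}.} It is enough to prove the bound along a further subsequence of any given subsequence. Apply Lemma \ref{L3} to the functions $\sigma_N$, $\sigma_j$, $\sigma_j\sigma_l$ in the full system, and to
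$$
\rho_j,\quad\rho_j\rho_l,\quad\sinh z,\quad\cosh z,\quad\rho_j\cosh z,\quad e^{ikz}\ \ (k\in\mathbb{Q})
$$
in the cavity system. Use a common sequence $t=t_N\to\infty$ with $2t\leq T_N$. From now on put
$$
\hat v_i=P_t\sigma_i,\qquad\hat r=|\hat v|^2/N,\qquad\nu=P_t^\circ(\rho,\cdot).
$$
By monotonicity and Lemma \ref{L3} (b),
\begin{equation}
\e R_N(T_N)^2\leq\e\bigl(P_t(\sigma_j\sigma_l)\bigr)^2=\e\hat r^2+o(1).
\label{red}
\end{equation}

The measure $\nu$ is pure, and it is independent of $z$ under $\p^\circ$. So Lemma \ref{L1} applies to it; let $v,r,y$ be as in that lemma. Put $\varphi_k(x)=e^{ikx}/\cosh x$ and note that $K_\tau\varphi_k=e^{-(1+k^2)\tau/2}\varphi_k$. We claim that
\begin{equation}
\sigma_N\sim\tanh y,\qquad\sigma_j\sim v_j,\qquad\varphi_k(\eta_N)\sim e^{-(1+k^2)\tau(r)/2}\varphi_k(y).
\label{tr}
\end{equation}
Let $\varphi$ be one of the three left sides and $\varphi^*$ the corresponding right side. Since $v=P^\circ_t\rho$ and $y=P_t^\circ z$, (\ref{spec}) shows that $\varphi^*$ is cavity slow. The average $\tilde\varphi$ of $\varphi e^{\eps z}$ over $\eps$ equals $\sinh z$, $\rho_j\cosh z$ or $e^{ikz}$, respectively. Lemma \ref{L1} says that $P_t^\circ\tilde\varphi\approx\varphi^*P_t^\circ\cosh z$.

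Now let $f$ be slow. By Lemma \ref{L2}, we may assume that $f$ does not depend on $\eps$, and $f'=f/\la\cosh z\ra^\circ$ is cavity slow. Using (\ref{dens}) and, twice, Lemma \ref{L3} (a), we obtain up to terms $o(1)$
$$
\e f\varphi=\e^\circ f'\tilde\varphi=\e^\circ f'P_t^\circ\tilde\varphi=\e^\circ f'\varphi^*P_t^\circ\cosh z=\e^\circ f'\varphi^*\cosh z=\e f\varphi^* .
$$
This proves (\ref{tr}).

We also have $\sigma_N\sim\hat v_N$ and $\sigma_j\sim\hat v_j$. The functions $\hat v_N,\hat v_j,\tanh y,v_j$ are all slow, by (\ref{spec}) and Lemma \ref{L2}. It follows that
$$
\hat v_N\approx\tanh y,\qquad\hat r\approx r .
$$
Pass to a subsequence along which the law of $(r,y)$ under $\p$ converges. Let $f$ be a Lipschitz function on $[0,1]$, so that $f(\hat r)$ is slow. Since $\hat r$ is invariant under permutations of the sites, (\ref{fields}) gives
$$
\e f(\hat r)\varphi_k(\eta_N)=\e f(\hat r)\,\e\varphi_k(X_1)+o(1),
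$$
and the same symmetry gives $\e f(\hat r)\hat v_N^2=\e f(\hat r)\hat r$. Combining these identities with (\ref{tr}), we find that in the limit, almost surely and for all rational $k$,
\begin{equation}
\e[\varphi_k(y)\,|\,r]=e^{(1+k^2)\tau(r)/2}\,\e\varphi_k(X_1),\qquad\e[\tanh^2y\,|\,r]=r .
\label{fin}
\end{equation}

For $s\geq\qea$, (\ref{K}) gives $e^{(1+k^2)\tau(s)/2}\e\varphi_k(X_1)=\e\varphi_k(X_s)$. The integrals of the functions $\varphi_k$ determine a probability measure, by the uniqueness of Fourier transforms. So, on the event $\{r\geq\qea\}$, the conditional law of $y$ given $r$ is that of $X_r$. The second identity in (\ref{fin}) then reads $U(r)=r$, which implies $r\leq q_*$. On the complementary event, $r<\qea\leq q_*$. Thus $r\leq q_*$ almost surely, and (\ref{red}) finishes the proof.
\qed

\end{document}
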